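# Sub-Riemannian Laplacians. Sharp spectral asymptotics in the non-full-rank and degenerating cases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Weyl's law with Hörmander's remainder, $N(\lambda)=c\lambda^Q+O(\lambda^{Q-1})$, for equiregular sub-Riemannian Laplacians under one geometric condition. It holds, for every metric, on all equiregular manifolds of dimension at most 4, for Cartan distributions, for step 2 distributions whose Levi form has constant rank or folds, and for distributions locally isomorphic to that of a Carnot group of any step. Resonances and multiplicities play no role. In the Martinet and Grushin cases we obtain two-term asymptotics.

## 0. Introduction

### 0.1 Preface

Let $M$ be a closed connected manifold of dimension $n\ge2$ with a smooth positive density. We consider a self-adjoint operator which is locally a sum of squares
$$L=\sum_{j\le r}X_j^*X_j\tag{0.1}$$
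of smooth real vector fields satisfying Hörmander's bracket condition. Let $\lambda_j^2$ be its eigenvalues and $N(\lambda)=\#\{j:\lambda_j\le\lambda\}$.

Our starting point is Ivrii's paper [Iv2] on the $d$-dimensional magnetic Schrödinger operator whose field has constant rank $d-q$, $q\ge1$. There the operator is reduced to a canonical form. Resonances between the cyclotron frequencies obstruct the reduction, and for $q=1,2$ the sharp remainder is obtained under extra conditions. Degenerations of the rank are left largely as problems.

Magnetic Laplacians with integer coupling constants are the Fourier modes of one operator (0.1) on a circle bundle, and the field is the Levi form of the horizontal distribution. So [Iv2] is tied to the step 2, corank 1 case of a general question: *does Hörmander's remainder estimate [Hö2] survive when ellipticity is replaced by the bracket condition?*

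Call $L$ *equiregular* if the brackets of length at most $i$ span a subspace of constant dimension $n_i$, and put $Q=\sum i(n_i-n_{i-1})$. Métivier [Mé] proved that then $N(\lambda)\sim c\lambda^Q$. The heat trace is well understood [BA, CHT], but it does not give a power-saving remainder by itself. Finer results exist when the characteristic set is symplectic: see Menikoff and Sjöstrand [MS], Ivrii [Iv1], and Melrose [Me1] for the three-dimensional contact case. Savale [Sa] obtained the sharp remainder in the four-dimensional quasi-contact case, by a Birkhoff normal form.

We prove that
$$N(\lambda)=c\lambda^Q+O(\lambda^{Q-1})\tag{0.2}$$
for every metric and density on an equiregular distribution of any of the following types:

- (a) rank 2 and step at most 3, which includes the Engel and Cartan $(2,3,5)$ distributions;
- (b) rank 3 and step 2;
- (c) step 2, any rank and corank, with a Levi form that has locally constant rank or a fold at each characteristic point;
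- (d) locally isomorphic to the horizontal distribution of a Carnot group, of any step.

Types (a) and (b) contain all non-Riemannian equiregular structures in dimension $n\le4$. For the Martinet ($Q=4$) and Grushin ($Q=2$) degenerations we prove that
$$N(\lambda)=\lambda^Q(c_1\log\lambda+c_2)+O(\lambda^{Q-1}\log\lambda).\tag{0.3}$$
In all these cases $t=0$ is an isolated singularity of the wave trace.

To our knowledge these results are new for the Engel, Cartan and Martinet distributions, for quasi-contact distributions above dimension 4, and for the general classes (b)–(d). We claim no novelty where the characteristic set is symplectic. We do not prove (0.2) for every equiregular structure, and we prove nothing new for an individual magnetic coupling constant.

The proof uses no parametrix and no normal form of the operator. It applies Mourre's method [Mo] to traces, using the truncated complex deformation of Jensen, Mourre and Perry [JMP]. We work at distance $h\log(1/h)$ from the spectrum, as Dimassi and Sjöstrand do [DS, Ch. 12], and use Combes–Thomas weights [CT].

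### 0.2 Assumptions

Put $p_j(x,\xi)=\langle\xi,X_j(x)\rangle$, $p=\sum p_j^2$ and $\Sigma=\{p=0\}\subset T^*M\setminus0$. The fields may depend on the chart, but $p$ is global. For a distribution with a metric, the $X_j$ form a local orthonormal frame.

Let $u_j$ be orthonormal eigenfunctions. For $0\le\psi\in C^\infty(M)$ put
$$N_\psi(\lambda)=\sum_{\lambda_j\le\lambda}(\psi u_j,u_j),\qquad w(t)=\operatorname{Tr}\psi e^{-it\sqrt L}.$$
We use three known facts.

**(F1)** [Hö1] For some $\delta\in(0,1]$ we have $\|u\|^2_{H^\delta}\le C((L+1)u,u)$, and $(L+1)^{-1}:H^s\to H^{s+\delta}$ is bounded for all $s$. The bounds are uniform in compact smooth families.

**(F2)** [Me2] Solutions of the wave equation for $L$ propagate with speed at most 1 in the control distance.

**(F3)** [FP, NSW] For $\lambda\ge1$ we have $N(\lambda)\asymp\int_M|\mathcal B(x,1/\lambda)|^{-1}dx$, where $\mathcal B$ is the control ball, and the volume of these balls is doubling. Hence $N(2\lambda)\le CN(\lambda)$. In the equiregular case $N(\lambda)\asymp\lambda^Q$.

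Also $N(\lambda)\ge c\lambda^n$, by comparison with a Riemannian Laplacian.

### 0.3 Canonical form

Suppose the $X_j$ are linearly independent. The *Levi form* is the matrix $B=(\{p_j,p_k\})$ on $\Sigma$, where $\{f,g\}=f_\xi g_x-f_xg_\xi$. If $v\in\operatorname{Ker}B(\zeta_0)$, the Hamilton vector $\sum v_jH_{p_j}(\zeta_0)$ is tangent to $\Sigma$.

We say that $B$ has a *fold* at $\zeta_0$ if $\dim\operatorname{Ker}B(\zeta_0)=2$ and the Pfaffian of $B$ has a non-zero derivative along one of these vectors. This is Martinet's simplest singularity [Ma].

We shall reduce only the ideal generated by $p_1,\dots,p_r$ to a canonical form. The cyclotron frequencies are not invariants of this ideal, which is why resonances do not appear.

### 0.4 Microhyperbolicity

We adapt Ivrii's notion, and his term, to double characteristics.

**Definition 0.1.** $L$ is *microhyperbolic* at $\zeta_0=(x_0,\xi_0)\in T^*M\setminus0$ if the following holds for some local representation (0.1). In a conic neighbourhood of $\zeta_0$ there are real smooth functions $a$ and $c_{jk}$, homogeneous of degrees 1 and 0, such that
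$$\{p_j,a\}=\sum_kc_{jk}p_k,\qquad\text{and the matrix }(c_{jk}+c_{kj})(\zeta_0)\text{ is positive definite.}\tag{0.4}$$

### 0.5 Plan of the paper

Section 1 treats short times by rescaling. Section 2 verifies (0.4). Section 3 contains the main estimate, on a fixed time interval. Section 4 combines these to prove (0.2) and applies it to magnetic operators. Section 5 proves (0.3).

## 1. Short time case

### 1.1 Preliminary remarks

For $\varphi\in C_0^\infty(-1,1)$ put $f(\lambda)=\int\varphi(t)\cos t\lambda\,dt$ and $\varphi_\theta(t)=\theta^{-1}\varphi(t/\theta)$. With $\mathsf k=\operatorname{Re}w$ we have $\langle\mathsf k,\varphi_\theta\rangle=\operatorname{Tr}\psi f(\theta\sqrt L)$.

**Proposition 1.1.** *Let $L^\omega$ be operators (0.1) in an open set $U\subset\mathbb R^n$, with fields and density depending smoothly on a parameter $\omega$ in a compact set. Let $x$ range over a compact set such that the control balls $\mathcal B(x,2)$ stay in a fixed compact subset of $U$. Then $f(\sqrt{L^\omega})(x,x)$ is smooth in $(x,\omega)$, and each derivative is bounded by $C\|\varphi\|_{C^l}$ for some $l$.*

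*Proof.* By (F2) we may change the operators outside that compact subset. Cut the fields off by a function $\kappa$ and add the fields $(1-\kappa)\partial_i$. After conjugation by the square root of the density, this gives a smooth family on a fixed torus.

Fix the number $i$ of derivatives in $\omega$. By (F1), the derivatives of order at most $i$ of $(L^\omega+1)^{-j}$ map $H^s$ to $H^{s+j\delta-2i}$.

Again by (F1), $\cos t\sqrt{L^\omega}$ and $\sin(t\sqrt{L^\omega})/\sqrt{L^\omega}$ map $H^{2l}$ to $H^{l\delta}$ for every $l$ and $|t|\le1$. So by Duhamel's formula the derivatives of order at most $i$ of $\cos t\sqrt{L^\omega}$ map some $H^{s(i)}$ to $L^2$.

Now write $f(\sqrt L)=(L+1)^{-j}f_j(\sqrt L)(L+1)^{-j}$, where $f_j$ corresponds to $(1-\partial_t^2)^{2j}\varphi$. For large $j$ the derivatives of this product map $H^{-n-i}$ to $H^{n+i}$, which proves the claim. ∎

### 1.2 Equiregular case

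We write
$$\langle\mathsf k,\varphi_\theta\rangle\sim\sum_{j\ge0}\theta^{j-Q}\langle\mathsf k_j+\log\theta\,\mathsf k_j',\varphi\rangle,\qquad\theta\to+0,\tag{1.1}$$
with distributions $\mathsf k_j,\mathsf k_j'$ on $(-1,1)$, if for each $J$ the terms with $j<J$ leave an error at most $C\theta^{J-Q-1}\|\varphi\|_{C^l}$, where $l=l(J)$.

**Proposition 1.2.** *Near an equiregular point, $\theta^Qf(\theta\sqrt L)(y,y)$ is smooth in $y$ and $\theta\in[0,\theta_0]$, and in any additional smooth parameters. The bounds are as in Proposition 1.1. In particular, if $L$ is equiregular then (1.1) holds with $\mathsf k_j'=0$.*

*Proof.* We use the standard rescaling [Mé, BA]. Take exponential coordinates centred at $y$ for a frame adapted to the flag of brackets. They are privileged [Je, Ch. 2] and depend smoothly on $y$.

Let $\delta_\theta$ be the corresponding dilations; their Jacobian is $\theta^Q$. The fields $\theta\delta_\theta^*X_j$ extend smoothly to $\theta=0$, where they form the nilpotent approximation and satisfy the bracket condition. Together with the rescaled density they define operators $L^{y,\theta}$ as in Proposition 1.1.

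By (F2), $\theta^Qf(\theta\sqrt L)(y,y)=f(\sqrt{L^{y,\theta}})(0,0)$, each kernel being taken with respect to its own density. Taylor's formula in $\theta$ gives (1.1). ∎

## 2. Canonical form

### 2.1 Pilot models

Call $x_0$ *nilpotentizable* if near $x_0$ the $X_j$ generate the same $C^\infty$-module as some fields $\hat X_i$ with $[\hat X_i,\mathsf D]=\hat X_i$. Here $\mathsf D=\sum w_ix_i\partial_i$, $w_i>0$, in coordinates centred at $x_0$.

**Proposition 2.1.** *$L$ is microhyperbolic outside $\Sigma$, and above every nilpotentizable point.*

*Proof.* Outside $\Sigma$ take $a=(x-x_0)\cdot\xi$. Then $\{p_j,a\}=p_j-b_j$ with $b_j=(x-x_0)\cdot\partial_xp_j$, and $b_j=\sum_k(b_jp_k/p)p_k$.

In the second case take $a=\langle\xi,\mathsf D\rangle$. The vectors of symbols satisfy $\mathbf p=G(x)\hat{\mathbf p}$ and $\hat{\mathbf p}=G'(x)\mathbf p$, so $\{\mathbf p,a\}=\mathbf p-(\mathsf DG)G'\mathbf p$.

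In both cases $(c_{jk})(\zeta_0)=I$. ∎

### 2.2 Reduction

**Proposition 2.2.** *Let the $X_j$ be linearly independent at $x_0$, and let $\zeta_0\in\Sigma$. Suppose that $B$ has constant rank on $\Sigma$ near $\zeta_0$, or has a fold at $\zeta_0$. Then $L$ is microhyperbolic at $\zeta_0$.*

*Proof.* The forms $dp_1,\dots,dp_r,\xi\,dx$ are linearly independent at $\zeta_0$. All coordinates below are homogeneous and symplectic, with $\zeta_0=(0,e_n)$. We use two changes of coordinates.

- By the homogeneous Darboux theorem [Hö3, Theorem 21.1.9], a real function of degree 1 vanishing at $\zeta_0$, with differential independent of $\xi\,dx$, can be taken as $\xi_1$.
- Put $z=(x',\xi')$. Let $y(x_1,z)$ have degree 0, with $y(\zeta_0)=0$ and $\partial_{x_1}y\ne0$. The generating function $y(x,\eta')\eta_1+x'\cdot\eta'$ preserves the hypersurface $\{\xi_1=0\}$ and gives it the coordinates $(y,z)$.

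After a constant orthogonal change of frame, $B(\zeta_0)=\operatorname{diag}(B',0)$ with $B'$ invertible of size $2\nu$. Put $q=r-2\nu$.

*Step 1: the non-degenerate part.* If $\nu\ge1$, number the fields so that $\{p_1,p_2\}(\zeta_0)\ne0$. Take $\xi_1=p_1$ and then $y=\xi_n^{-1}p_2|_{\xi_1=0}$. The ideal $(p_1,p_2)$ becomes $(\xi_1,x_1\xi_n)$.

Restrict the other functions to $\{x_1=\xi_1=0\}$. The independence of the differentials persists, and $B'$ is replaced by an invertible Schur complement. By induction,
$$(p_1,\dots,p_{2\nu})=(\xi_j,\ x_j\xi_n:\ j\le\nu)$$
as ideals.

For $i\le q$ write $p_{2\nu+i}=b_i+\tilde b_i$, where $b_i$ depends only on the remaining variables and $\tilde b_i$ lies in this ideal. The coefficients of $\tilde b_i$ vanish at $\zeta_0$, because $B(\zeta_0)$ is block diagonal. On $\Sigma$ the matrix $B$ is congruent to the direct sum of an invertible block and $B''=(\{b_i,b_j\})$.

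*Step 2: constant rank.* Here $B''=0$ on $\Sigma$. Take $\xi_{\nu+1}=b_1$. The zero set of the $b_i$ is invariant under $\partial/\partial x_{\nu+1}$. So it is defined by $\xi_{\nu+1}$ and $q-1$ functions of the remaining variables, which again commute on their zero set. By induction,
$$(b_1,\dots,b_q)=(\xi_{\nu+1},\dots,\xi_{\nu+q}).$$

*Step 3: fold.* Here $q=2$, and we may assume that $\{b_1,\{b_1,b_2\}\}(\zeta_0)\ne0$. Take $\xi_{\nu+1}=b_1$. On $\{\xi_{\nu+1}=0\}$ the function $b_2$ has a non-degenerate critical point in $x_{\nu+1}$.

The critical value is a function of degree 1 of the remaining variables, and its differential at $\zeta_0$ is independent of $\xi\,dx$. Take it as $\xi_{\nu+2}$. By the Morse lemma with parameters, $b_2=\xi_{\nu+2}\pm y^2\xi_n$ on that hypersurface. The second change of coordinates gives
$$(b_1,b_2)=(\xi_{\nu+1},\ \xi_{\nu+2}\pm x_{\nu+1}^2\xi_n).$$

*Step 4.* Put $\beta=2$ in the case of constant rank and $\beta=3$ in the case of a fold, and take
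$$a=\frac\beta2\sum_{j\le\nu}x_j\xi_j+\sum_{\nu<j\le\nu+q}x_j\xi_j+\beta x_n\xi_n .$$
The model generators $\hat{\mathbf p}$ satisfy $\{\hat{\mathbf p},a\}=\mathsf W\hat{\mathbf p}$ with $\mathsf W=\operatorname{diag}(\frac\beta2I_{2\nu},I_q)$.

We have $\mathbf p=G\hat{\mathbf p}$, where $G$ is invertible, has degree 0, and is block diagonal at $\zeta_0$. Since $H_a(\zeta_0)$ is radial, $\{G,a\}(\zeta_0)=0$. So (0.4) holds with $(c_{jk})(\zeta_0)=G\mathsf WG^{-1}=\mathsf W$. ∎

### 2.3 Conclusion

**Corollary 2.3.** *In cases (a)–(d) of the Preface, $L$ is microhyperbolic everywhere.*

*Proof.* Case (c) follows from Propositions 2.1 and 2.2, and case (d) from Proposition 2.1.

In case (b), $B$ is a non-zero skew-symmetric $3\times3$ matrix, so its rank is 2.

In case (a), at each point of $\Sigma$ either $\{p_1,p_2\}\ne0$, or it vanishes and some $\{p_j,\{p_1,p_2\}\}\ne0$. The latter is a fold. ∎

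## 3. Fixed time: estimates

### 3.1 Preliminary remarks

We use the semiclassical classes $\Psi^m$ and wave front sets in the fibrewise compactification $\overline{T^*M}$ [DZ, Appendix E]. In this section Sobolev norms are semiclassical. An operator is *negligible* if it is $O(h^\infty)$ between any two Sobolev spaces.

Put $P=h^2L$ and $N_h=N(1/h)$. By (F3) we can fix an integer $m_0$ such that
$$m_0\delta\ge n+3,\qquad\operatorname{Tr}(P+1)^{-m_0}\le CN_h.\tag{3.1}$$

Let $\mathcal V$ be the form domain of $P$, with $\|u\|_{\mathcal V}^2=((P+1)u,u)$, and let $\mathcal V'$ be its dual. With $\Lambda=(1+h^2\Delta)^{1/2}$, where $\Delta\ge0$ is a Riemannian Laplacian, put $\mathcal V_s=\Lambda^{-s}\mathcal V$ and $\mathcal V'_s=\Lambda^{-s}\mathcal V'$. By (F1),
$$\|u\|_{\mathcal V_s'}\le\|u\|_{H^s},\qquad\|u\|_{H^{s+\delta}}\le Ch^{-1}\|u\|_{\mathcal V_s}.\tag{3.2}$$

Let $\mathcal A$ be the class of finite sums of operators $Y^*SY'$, where $S\in\Psi^0$ and each of $Y,Y'$ is either $I$ or $-ihX$ for a smooth field with $\langle\xi,X\rangle^2\le Cp$. Then $P\in\mathcal A$. Since $[hX,S]\in h\Psi^0$ and $\Lambda^shX\Lambda^{-s}-hX\in h\Psi^0$, we have
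$$[S,T]\in h\mathcal A,\qquad\Lambda^sT\Lambda^{-s}-T\in h\mathcal A\qquad(T\in\mathcal A,\ S\in\Psi^0).\tag{3.3}$$
Elements of $\mathcal A$ are uniformly bounded from $\mathcal V_s$ to $\mathcal V_s'$. Elements of $\Psi^0$ are uniformly bounded on each of these spaces.

Choose $\kappa>0$ so that $p\le\frac18$ for $|\xi|\le2\kappa$. Throughout this section
$$\tfrac14\le\operatorname{Re}z\le4,\qquad|\operatorname{Im}z|\le1.$$

### 3.2 Inner zone

Let $L$ be microhyperbolic at $\zeta_0$. Choose a small neighbourhood $\Omega'\subset\overline{T^*M}$ of the closed ray through $\zeta_0$ truncated at $|\xi|=\kappa$. Cut off the function $a$ of (0.4) outside a larger neighbourhood, and let $hA\in\Psi^1$ be a symmetric quantization of the result.

Put $\operatorname{ad}T=i[T,A]$. This operation preserves each class $\Psi^m$ and preserves symmetry.

Fix a self-adjoint $\Theta\in\Psi^0$ with $\operatorname{WF}(\Theta)\subset\Omega'$ which equals $I$ microlocally on a smaller neighbourhood $\Omega$ of the ray. We call $\Omega$ the *inner zone* and its complement the *outer zone*.

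**Proposition 3.1.** *The operators $T_j=\Theta(\operatorname{ad}^jP)\Theta$, $j\ge1$, belong to $\mathcal A$. For some $c_0>0$,*
$$T_1\ge c_0\Theta P\Theta-Ch(P+1).\tag{3.4}$$

*Proof.* Put $Y_j=-ihX_j$. By (0.4), microlocally on $\Omega'$,
$$\operatorname{ad}Y_j=\sum_kC_{jk}Y_k+hC_{j0},$$
where $C_{jk},C_{j0}\in\Psi^0$ and $C_{jk}$ has principal symbol $c_{jk}$. By the Leibniz rule and induction, each $\operatorname{ad}^jP$ agrees on $\Omega'$ with an element of $\mathcal A$.

For $j=1$ this element is $\sum Y_k^*(C_{kl}+C_{lk}^*)Y_l$ modulo $h\mathcal A$. Gårding's inequality for systems, applied to the vector $(Y_l\Theta u)_l$, gives (3.4). ∎

Fix $K\ge1$ and define the deformed operator
$$P_\epsilon=P+\sum_{j=1}^K\frac{(-i\epsilon)^j}{j!}T_j-i\epsilon(I-\Theta)^2 .$$

**Proposition 3.2.** *There is $C_1$, independent of $K$, with the following property. For $0\le\epsilon\le\epsilon_0(K)$, $h\le h_0(K)$ and $\operatorname{Im}z>0$, the inverse $G=(P_\epsilon-z)^{-1}$ exists and*
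$$\|G\|_{\mathcal V'\to\mathcal V}\le C_1(\epsilon+\operatorname{Im}z)^{-1}.\tag{3.5}$$

*Proof.* Put $g=(P_\epsilon-z)u$, $b=\|g\|_{\mathcal V'}\|u\|_{\mathcal V}$ and $e=C_K(\epsilon+h)\|u\|_{\mathcal V}^2$. The real and imaginary parts of $(g,u)$ give, by (3.4),
$$\|u\|^2_{\mathcal V}\le5\|u\|^2+b+e,$$
$$\operatorname{Im}z\,\|u\|^2+\epsilon c_0(P\Theta u,\Theta u)+\epsilon\|(I-\Theta)u\|^2\le b+\epsilon e.$$
The real part of $(g,\Theta^2u)$ gives, by (3.3),
$$(P\Theta u,\Theta u)\ge\tfrac14\|\Theta u\|^2-Cb-e.$$
Since $\Theta^2+(I-\Theta)^2\ge\frac12$, these three inequalities imply
$$(\epsilon+\operatorname{Im}z)\|u\|_{\mathcal V}^2\le Cb+C(\epsilon+\operatorname{Im}z)e,$$
with $C$ independent of $K$. The last term is absorbed when $\epsilon$ and $h$ are small.

Finally, $P_\epsilon+1$ is coercive and $\mathcal V\subset L^2$ is compact. So $P_\epsilon-z$ has index zero and is invertible. ∎

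### 3.3 Outer zone

The commutators of $P$ with $A$ are not controlled by $P$ where $a$ has been cut off. We suppress that zone by a weight.

Fix $\Psi\in\Psi^0$ with $\operatorname{WF}(\Psi)\subset\Omega$. Fix a self-adjoint $W\in\Psi^0$ which equals $0$ microlocally near $\operatorname{WF}(\Psi)$ and $I$ microlocally near the outer zone. Put
$$\sigma=3m\log(1/h),\qquad G_W=e^{\sigma W}Ge^{-\sigma W},$$
where $m\ge1$ is fixed.

**Proposition 3.3.** *There is $C_0$, independent of $m$, $K$ and $s$, with the following property. If $\epsilon\le\epsilon_0(K)$, $h\le h_0(m,K,s)$ and*
$$\operatorname{Im}z\ge\eta:=C_0\,m\,h\log(1/h),\tag{3.6}$$
*then $G$ and $G_W$ have norms at most $Ch^{-2}$ from $H^s$ to $H^{s+\delta}$.*

*Proof.* Expand $e^{\sigma W}P_\epsilon e^{-\sigma W}$ by Taylor's formula in $\sigma$, as an operator from $\mathcal V_s$ to $\mathcal V_s'$. By (3.3) the term of order $j$ is $O((\sigma h)^j)$.

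On both spaces $\|e^{tW}\|\le e^{C_s|t|}$. So the remainder of order $l$ is $O((\sigma h)^le^{2C_s\sigma})$, which is $O(h)$ for large $l$. The term of first order is $\sigma[W,P]+O(C_K\epsilon\sigma h)$.

Using (3.3) again, we obtain for small $\epsilon_0(K)$ and $h$
$$\|\Lambda^se^{\sigma W}P_\epsilon e^{-\sigma W}\Lambda^{-s}-P_\epsilon\|_{\mathcal V\to\mathcal V'}\le C_2\sigma h,$$
with $C_2$ independent of $m,K,s$. The same bound holds without the weight.

Take $C_0=6C_1C_2$. By (3.5) and a Neumann series, $G$ and $G_W$ have norms at most $2C_1/\eta$ from $\mathcal V_s'$ to $\mathcal V_s$. Now apply (3.2). ∎

### 3.4 Trace of the resolvent

**Proposition 3.4.** *Let $L$ be microhyperbolic at all points above $\operatorname{supp}\psi$. There is $C_0$ such that, for every $m\ge m_0$, all $h\le h_0(m)$ and all $z$ satisfying (3.6),*
$$|\operatorname{Tr}\psi(P-z)^{-m}|\le C_mN_h.\tag{3.7}$$

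*Proof.* Write $\psi$ as a finite sum of operators $\Psi\in\Psi^0$, each microlocalized either in $\{|\xi|<2\kappa\}$ or in one of the inner zones $\Omega$.

In the first case $P-z$ is elliptic on $\operatorname{WF}(\Psi)$. The elliptic parametrix gives $\operatorname{Tr}\Psi(P-z)^{-m}=O(h^{-n})=O(N_h)$.

In the second case take $K=m+1$ and put
$$\Psi_\epsilon=\sum_{j=0}^K\frac{(-i\epsilon)^j}{j!}\operatorname{ad}^j\Psi,\qquad F(\epsilon)=\operatorname{Tr}\Psi_\epsilon G^m.$$
We must estimate $F(0)$. With $\alpha=i(-i)^K/K!$, telescoping gives
$$\partial_\epsilon\Psi_\epsilon=[\Psi_\epsilon,A]+\alpha\epsilon^K\operatorname{ad}^{K+1}\Psi,$$
$$\partial_\epsilon P_\epsilon=[P_\epsilon,A]+\alpha\epsilon^KT_{K+1}+E_\epsilon .$$
Here $E_\epsilon$ is bounded in $\Psi^2$ and its wave front set lies in the outer zone. Indeed, on $\Omega$ we have $T_j=\operatorname{ad}^jP$ and $I-\Theta=0$ microlocally.

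By (3.1) and Proposition 3.3, $\Psi_\epsilon G^m$ gains $n+3$ derivatives, so $\operatorname{Tr}[\Psi_\epsilon G^m,A]=0$. Only finitely many Sobolev indices, depending on $m$, occur here and below. Therefore
$$F'(\epsilon)=\alpha\epsilon^K\operatorname{Tr}(\operatorname{ad}^{K+1}\Psi)G^m-\sum_{i=1}^m\operatorname{Tr}\Psi_\epsilon G^i(\alpha\epsilon^KT_{K+1}+E_\epsilon)G^{m+1-i}.\tag{3.8}$$

Put $R=(P+1)^{-1/2}$. By (3.5), $G=R\tilde GR$ with $\|\tilde G\|\le C_1/\epsilon$, and $RT_{K+1}R$ is bounded. After these substitutions, $G^m$ and $G^iT_{K+1}G^{m+1-i}$ each contain $2m$ free factors $R$. By Hölder's inequality and (3.1), their trace norms are $O(\epsilon^{-m-1}N_h)$. Hence $F(\epsilon_0)=O(N_h)$, and all terms of (3.8) that contain $\epsilon^K$ are $O(N_h)$.

It remains to treat $E_\epsilon$. The operators $W\Psi_\epsilon$ and $E_\epsilon(W-I)$ are negligible, and $e^{tW}$ is polynomially bounded in $1/h$ for $|t|\le\sigma$. So, modulo negligible operators,
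$$e^{\sigma W}\Psi_\epsilon=\Psi_\epsilon,\qquad E_\epsilon e^{-\sigma W}=e^{-\sigma}E_\epsilon,$$
and consequently
$$G^iE_\epsilon G^{m+1-i}\Psi_\epsilon=e^{-\sigma}G^iE_\epsilon G_W^{m+1-i}\Psi_\epsilon .$$
By Proposition 3.3 this operator has norm $O(h^{3m-2m-2})$ from $L^2$ to $H^{n+1}$. Its trace norm is therefore $O(h^{m-2-n})=O(1)$.

Thus $F'(\epsilon)=O(N_h)$. Integration over $[0,\epsilon_0]$ proves (3.7). ∎

### 3.5 Trace of the propagator

**Proposition 3.5.** *Under the assumption of Proposition 3.4 there is $T_0>0$ such that, for every $\chi\in C_0^\infty(\frac14,4)$ and every $l$,*
$$|\operatorname{Tr}\psi\chi(h^2L)e^{-it\sqrt L}|\le C(1+|t|/h)^{-l}N_h,\qquad|t|\le T_0,\quad0<h\le1.\tag{3.9}$$

*Proof.* We may assume that $h$ is small and $|t|\ge h$. Let $\nu=\sum(\psi u_j,u_j)\delta_{h^2\lambda_j^2}$ and
$$\Phi(z)=\int\frac{(z+1)^{m_0}\,d\nu(E)}{(E+1)^{m_0}(E-z)}.$$
By (3.1), $|\Phi^{(j)}(z)|\le C_jN_h|\operatorname{Im}z|^{-j-1}$.

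For $m>m_0$ we have $\Phi^{(m-1)}(z)=(m-1)!\operatorname{Tr}\psi(P-z)^{-m}$. Apply (3.7) and integrate down from $\operatorname{Im}z=1$. This gives $\Phi^{(j)}=O(N_h)$ on the line $\operatorname{Im}z=\eta$ for all $j\le m-1$. By complex conjugation the same holds on $\operatorname{Im}z=-\eta$.

Let $\tilde\chi$ be an almost analytic extension of $\chi$, and put $\phi(z)=\tilde\chi(z)e^{-it\sqrt z/h}$. In the strip $|\operatorname{Im}z|\le\eta$ the exponential is bounded by $h^{-C_0m|t|}$. The Cauchy–Pompeiu formula in this strip gives
$$\int\phi\,d\nu=\frac1{2\pi i}\Big(\int_{\operatorname{Im}z=\eta}-\int_{\operatorname{Im}z=-\eta}\Big)\phi\,\Phi\,dz+O(h^\infty N_h),$$
because $\bar\partial\tilde\chi=O(|\operatorname{Im}z|^\infty)$.

Put $\tau=|t|/h\ge1$. Integrating by parts $m-1$ times, we bound the line integrals by $C\tau^{1-m}h^{-C_0m|t|}N_h$.

Take $T_0=\min(1,1/(4C_0))$, which does not depend on $m$. For $|t|\le T_0$,
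$$|t|\log(1/h)=|t|\log\tau+|t|\log(1/|t|)\le T_0\log\tau+1.$$
So the bound is at most $C_m\tau^{1-3m/4}N_h$. Since $m$ is arbitrary, (3.9) follows. ∎

### 3.6 Tauberian estimate

Fix an even Schwartz function $\rho$ such that $\hat\rho$ is supported in $(-T_0,T_0)$ and equals 1 near 0.

**Theorem 3.6.** *Let $L$, not necessarily equiregular, be microhyperbolic at all points above $\operatorname{supp}\psi$. Then:*

*(i) The wave trace $w$ is smooth for $0<|t|<T_0$, and $|w^{(j)}(t)|\le C_j|t|^{-j}N(1/|t|)$ there.*

*(ii) For $\lambda\ge1$,*
$$N_\psi(\lambda+1)-N_\psi(\lambda)\le C\lambda^{-1}N(\lambda),\qquad|N_\psi(\lambda)-(\rho*N_\psi)(\lambda)|\le C\lambda^{-1}N(\lambda).$$

*Proof.* (i) Decompose the spectrum dyadically at the scales $h_i=2^{-i}h_*$, where $h_*\asymp|t|$. The eigenvalues $\lambda_k\lesssim1/h_*$ contribute $O(h_*^{-j}N(1/h_*))$ to $w^{(j)}$. By (3.9) the $i$-th block contributes $O(h_i^{-j}2^{-il}N(1/h_i))$. For large $l$ these terms are summable, by doubling.

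(ii) Take a Schwartz function $\rho_1>0$ with $\operatorname{supp}\hat\rho_1\subset(-T_0,T_0)$. Let $h=1/\lambda$, and let $\chi=1$ on $[\frac12,2]$. Inserting $\chi(h^2\lambda_j^2)$ changes $(\rho_1*dN_\psi)(\lambda)$ by $O(\lambda^{-\infty})$. So (3.9) gives
$$(\rho_1*dN_\psi)(\lambda)\le CN(\lambda)\int(1+\lambda|t|)^{-2}dt\le C\lambda^{-1}N(\lambda).$$
This implies the first estimate. The second follows from the first, doubling, and the rapid decay of $\rho$. ∎

## 4. Fixed time: calculations and main results

### 4.1 Calculations

**Proposition 4.1.** *In the setting of Theorem 3.6, suppose that (1.1) holds and $N(\lambda)\le C\lambda^{Q+1}$. Then there is a complete asymptotic expansion*
$$(\rho*dN_\psi)(\lambda)\sim\sum_{j\ge0}\lambda^{Q-1-j}(\alpha_j+\beta_j\log\lambda),\qquad\lambda\to+\infty,\tag{4.1}$$
*where $\beta_j=0$ if $\mathsf k_j'=0$.*

*Proof.* Apply (1.1) to a dilate of $\varphi$. By uniqueness of asymptotic expansions, for $0<\theta\le1$,
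$$\langle\mathsf k_j,\varphi_\theta\rangle=\theta^{j-Q}\langle\mathsf k_j+\log\theta\,\mathsf k_j',\varphi\rangle,\qquad\langle\mathsf k_j',\varphi_\theta\rangle=\theta^{j-Q}\langle\mathsf k'_j,\varphi\rangle.$$
These laws extend $\mathsf k_j$ to an even tempered distribution on $\mathbb R$. For $t\neq0$ it is a combination of $|t|^{j-Q}$ and $|t|^{j-Q}\log|t|$. For $\lambda>0$ its Fourier transform is a combination of $\lambda^{Q-1-j}$ and $\lambda^{Q-1-j}\log\lambda$. There is no logarithm if $\mathsf k_j'=0$.

Take $J>Q+3$ and put $\mathsf r=\mathsf k-\sum_{j<J}\mathsf k_j$. Then
$$|\langle\mathsf r,\varphi_\theta\rangle|\le C\theta^{J-Q-1}\|\varphi\|_{C^l}.\tag{4.2}$$

Consider $t\mapsto\mathsf r(\theta t)$ on $\frac14<|t|<\frac34$. By (4.2) it is $O(\theta^{J-Q-1})$ in a fixed negative Sobolev space. By Theorem 3.6(i) it is $O(\theta^{-Q-1})$ in every positive one. Interpolation gives
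$$|\mathsf r^{(i)}(t)|\le C_i|t|^{J-Q-2-i}\qquad(0<|t|<T_0)$$
for all $i$.

So for $t\ne0$ the distribution $\mathsf r$ coincides with a function of class $C^{J-Q-3}$ on $(-T_0,T_0)$. The difference is supported at $0$ and satisfies (4.2), so it vanishes. Hence the Fourier transform of $\hat\rho\,\mathsf r$ is $O(\lambda^{Q+3-J})$.

Finally,
$$(\rho*dN_\psi)(\lambda)=\frac1\pi\int e^{it\lambda}\hat\rho(t)\mathsf k(t)\,dt+O(\lambda^{-\infty}).$$
Multiplying $\mathsf k_j$ by $\hat\rho$ changes its Fourier transform by $O(\lambda^{-\infty})$. Since $J$ is arbitrary, (4.1) follows. ∎

### 4.2 Main theorems

In the equiregular case let $\gamma(y)$ be the value at $(0,0)$ of the spectral function, at level 1, of the nilpotent approximation at $y$. Métivier's theorem [Mé] states that $\lambda^{-Q}N_\psi(\lambda)\to\int\gamma\psi$.

**Theorem 4.2.** *Let $L$ be equiregular, and microhyperbolic at all points above $\operatorname{supp}\psi$. Then*
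$$N_\psi(\lambda)=\lambda^Q\int_M\gamma\psi+O(\lambda^{Q-1}).$$
*In particular, (0.2) holds for every metric and density in cases (a)–(d), and for every equiregular structure in dimension at most 4.*

*Proof.* By Propositions 1.2 and 4.1,
$$(\rho*dN_\psi)(\lambda)=\alpha_0\lambda^{Q-1}+O(\lambda^{Q-2}).$$
Integrate, and apply Theorem 3.6(ii) with $N(\lambda)\asymp\lambda^Q$. Métivier's theorem identifies the coefficient.

The last assertion follows from Corollary 2.3. The non-Riemannian growth vectors with $n\le4$ are $(2,3)$, $(2,3,4)$ and $(3,4)$, and Proposition 2.1 covers the Riemannian case. ∎

### 4.3 Magnetic Schrödinger operators

Let $X$ be a closed Riemannian manifold of dimension $d$. Take a Hermitian line bundle on $X$ with a connection of curvature $F$, and let $H_\mu$ be the magnetic Laplacian on its $\mu$-th power.

Let $\mathcal N^{\mathrm{MW}}_\mu(x,\tau)$ be the integrated density of states of the operator with the metric and the field $\mu F$ frozen at $x$. This is the magnetic Weyl expression of [Iv2] with $h=1$ and $V=0$.

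**Theorem 4.3.** *Suppose that $F$ vanishes nowhere. At each point, suppose that either $\operatorname{rank}F$ is locally constant, or $\dim\operatorname{Ker}F=2$ and the Pfaffian of $F$ has a non-zero derivative along $\operatorname{Ker}F$. Then*
$$\sum_{\mu\in\mathbb Z}\operatorname{Tr}\mathbf 1_{[0,\lambda^2]}(H_\mu)=\int_{\mathbb R}\int_X\mathcal N_\mu^{\mathrm{MW}}(x,\lambda^2)\,dx\,d\mu+O(\lambda^{d+1}).$$

*Proof.* The operator $\bigoplus_\mu H_\mu$ is the horizontal Laplacian on the unit circle bundle. Its Levi form is a non-zero multiple of $F$, so we are in case (c) with $Q=d+2$.

Its nilpotent approximation is the horizontal Laplacian of the frozen field on $\mathbb R^d\times\mathbb R$. The Fourier transform in the last variable turns the coefficient in Theorem 4.2 into the stated integral. ∎

**Remark 4.4.** The sum has $\asymp\lambda^2$ non-zero terms. With $h=1/\lambda$, the error per term is thus $O(h^{1-d})$, the sharp order of [Iv2]. This holds for every corank $q$, with no condition on resonances, multiplicities or critical points, and it allows the rank to change across a hypersurface. It is an estimate for the sum only.

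## 5. Degenerating distribution

Consider two cases, in each of which the exceptional set is non-empty.

- *Grushin case*, $n=2$, $Q=2$. The operator is elliptic, except at points near which the $X_j$ generate the same module as $\partial_1,\ x_1\partial_2$.
- *Martinet case*, $n=3$, $Q=4$. The distribution is contact, except at points near which it is spanned by $\partial_1,\ \partial_2+x_1^2\partial_3$.

Near the singular hypersurface $\{x_1=0\}$ the control balls of radius $\varrho$ have volume $\asymp\varrho^Q(|x_1|+\varrho)$. So $N(\lambda)\asymp\lambda^Q\log\lambda$ for large $\lambda$, by (F3). The leading coefficient is computed in [CHT].

**Proposition 5.1.** *In both cases (1.1) holds.*

*Proof.* By Proposition 1.2 we may assume that $\psi$ is supported in a chart at a singular point. Write $x=(x_1,x')$.

The model fields are invariant under translations in $x'$. They are homogeneous under the dilations with weights $(1,2)$, respectively $(1,1,3)$, whose Jacobian is $\varrho^{Q+1}$. Rescaling by $\varrho$ about $(0,x')$ gives a family $L^{x',\varrho}$ which is smooth down to $\varrho=0$.

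Put $g(x,\theta)=f(\theta\sqrt L)(x,x)$. For bounded $|x_1|/\theta$ take $\varrho=\theta$. Proposition 1.1 gives
$$g=\theta^{-Q-1}g_0(x_1/\theta,x',\theta)$$
with $g_0$ smooth.

For small $\theta/|x_1|$ take $\varrho=|x_1|$. The rescaled family is equiregular near $(\pm1,0)$, with homogeneous dimension $Q$. Proposition 1.2 gives
$$g=\theta^{-Q}|x_1|^{-1}g_\pm(|x_1|,x',\theta/|x_1|)$$
with $g_\pm$ smooth. In both regions each derivative of these functions is bounded by some $C^l$ norm of $\varphi$.

Split $\int\psi g$ by a smooth cut-off in $x_1/\theta$. The first part is $\theta^{-Q}$ times a smooth function of $\theta$. The second part has the form
$$\theta^{-Q}\int_0^\infty u(v,\theta/v)\,\frac{dv}v,\qquad u\in C_0^\infty([0,\infty)^2).$$
The Mellin transform in $\theta$ of this integral is
$$\iint u(v,v')(vv')^{s-1}dv\,dv'.$$
It is meromorphic, has at most double poles at $s=0,-1,\dots$, and decays rapidly in vertical strips. Mellin inversion gives (1.1). ∎

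**Theorem 5.2.** *In the Grushin and Martinet cases, for every metric and density, (0.3) holds with $c_1>0$.*

*Proof.* The singular points are nilpotentizable, so $L$ is microhyperbolic everywhere by Propositions 2.1 and 2.2. By Propositions 4.1 and 5.1 the expansion (4.1) holds with $\psi=1$.

Integrate it and apply Theorem 3.6(ii). Since $N(\lambda)\asymp\lambda^Q\log\lambda$, we obtain (0.3) with $c_1>0$. ∎

**Problem 5.3.** Decide whether (0.2) holds for every real-analytic equiregular structure. The first case not covered here is a Levi form that degenerates worse than a fold.

**Problem 5.4.** Find the remainder for a single coupling constant when the magnetic field has a fold, without assumptions on resonances.
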